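\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\calV}{\mathcal V}
\newcommand{\calH}{\mathcal H}
\newcommand{\calT}{\mathcal T}
\allowdisplaybreaks

\begin{document}
\title[Universality of blowup for periodic gCLM]{The Periodic Generalized Constantin--Lax--Majda Equation:\\ Blowup Rate and Universality for Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how smooth odd solutions of the periodic generalized
Constantin--Lax--Majda equation blow up when the vorticity is negative on a
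half-period and has a simple zero at the origin. For every \(0<a<1\), all such
solutions blow up at the self-similar rate \((T-t)^{-1}\). For
\(0<a<1-1/\sqrt2\), and for \(a=1/2\), all of them converge uniformly, after
rescaling, to one focusing whole-line profile. At \(a=1/2\) the limit is the
explicit rational profile with spatial exponent \(1/3\). The data need not be
close to a profile, monotone, or convex. The proofs are analytic. They rest on
a differential inequality for a truncated moment and on a relative entropy
that pairs the vorticity with its inverse power \(|\omega|^{-a}\).
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the generalized Constantin--Lax--Majda (gCLM) equation
\begin{equation}\label{eq:gclm}
 \omega_t+au\omega_x=u_x\omega,\qquad u_x=H_{\T}\omega,\qquad u(0,t)=0,
 \qquad \T=\R/(2\pi\mathbb Z),
\end{equation}
for odd vorticity and transport strength \(0<a<1\). Here \(H_\T\) is the
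Hilbert transform, with multiplier \(-i\operatorname{sgn}k\).

The computations of Lushnikov, Silantyev, and Siegel \cite{LSS} suggest that a
singular solution forgets its initial shape and approaches a profile that
depends only on \(a\). Huang, Qin, Wang, and Wei \cite{HQWW} constructed
candidate profiles on the line. Hou, Qin, and Song \cite{HQS1} constructed them
for the periodic problem, and in \cite{HQS2} they realized the noncritical ones
by specially selected smooth data. These results do not say whether a given
datum, such as \(-\sin x\), produces one of the profiles. They leave room for
other profiles, for oscillation in the rescaled time, and for faster blowup.

We exclude faster blowup, for a class of large data, throughout \(0<a<1\). In
an explicit set of parameters we exclude all three alternatives: the profile of
\cite{HQWW,HQS1} attracts the whole class.

\subsection{Stationary profiles and main results}

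A function \((T-t)^{-1}\Omega_a(x/(T-t)^{\gamma_a})\) solves the gCLM equation
on the line when
\begin{equation}\label{eq:profile-intro}
 (\gamma_ax+aU_a)\Omega_a'=(U_a'-1)\Omega_a,\qquad
 U_a'=H_\R\Omega_a,\qquad U_a(0)=0.
\end{equation}
For \(0<a<1/2\), let \((\Omega_a,\gamma_a)\) be a focusing solution given by
the fixed-point construction of \cite{HQWW,HQS1}. No closed formula is known
for the profile or for the exponent \(\gamma_a\in(0,1)\). At \(a=1/2\) we take
the explicit solution of \cite{Chen20,LSS},
\begin{equation}\label{eq:explicit-intro}
 \Omega_{1/2}(x)=-\frac{16}{3}\,\frac{x}{(1+x^2)^2},\qquad
 \gamma_{1/2}=\frac13 .
\end{equation}

Let \(\mathcal X\) be the set of odd \(\omega_0\in C^\infty(\T)\) such that
\begin{equation}\label{eq:class}
 \omega_0\le0\ \text{on }(0,\pi),\qquad \omega_0'(0)<0,\qquad
 H_\T\omega_0(z)<0\ \text{at each zero }z\in(0,\pi)\text{ of }\omega_0 .
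\end{equation}
The last condition is empty when \(\omega_0<0\) on \((0,\pi)\). By
\eqref{eq:biot} below, it also holds when \(\omega_0\) is negative on an
interval \((0,x_0)\) and vanishes on \([x_0,\pi]\). We denote the maximal
existence time of the smooth solution by \(T\).

The first theorem gives the size of the singularity in the full parameter
range.

\begin{theorem}[Blowup rate]\label{thm:rate}
Let \(0<a<1\) and \(\omega_0\in\mathcal X\). Then \(T<\infty\). Put
\(\lambda(t)=\bigl((T-t)|\omega_x(0,t)|\bigr)^{-1}\). There are
\(c,C,\sigma>0\) such that the following hold for \(0\le t<T\).
\begin{enumerate}[label=\emph{(\roman*)}]
\item The blowup is of type I:
\[
 \frac c{T-t}\le\|\omega(t)\|_{L^\infty}\le\frac C{T-t}.
\]
\item For \(0<|x|\le\pi\),
\[
 (T-t)|\omega(x,t)|\le
 C\min\Bigl\{\frac{|x|}{\lambda(t)},\Bigl(\frac{\lambda(t)}{|x|}\Bigr)^{\sigma}\Bigr\}.
\]
Moreover, \((T-t)|\omega(x,t)|\ge|x|/(2\lambda(t))\) for \(|x|\le c\lambda(t)\).
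\item If \(a\le1/2\), then \(\lambda(t)\le C(T-t)^\sigma\), and \(\omega\) stays
bounded outside every neighborhood of the origin.
\end{enumerate}
\end{theorem}

Our main result identifies the shape of the singularity. Set
\[
 a_0:=1-\frac1{\sqrt2}=0.2928\ldots .
\]

\begin{theorem}[Universality]\label{thm:main}
Let \(0<a<a_0\) or \(a=1/2\). For every \(\omega_0\in\mathcal X\) there is
\(\lambda_*>0\) such that
\begin{equation}\label{eq:main}
 \lim_{t\uparrow T}\ \sup_{|x|\le\pi}
 \left|(T-t)\,\omega(x,t)-
 \Omega_a\Bigl(\frac{x}{\lambda_*(T-t)^{\gamma_a}}\Bigr)\right|=0 .
\end{equation}
In addition, \(|\omega(x,t)|\le C|x|^{-1/\gamma_a}\) for \(0<|x|\le\pi\) and
\(0\le t<T\).
\end{theorem}

Thus the initial datum enters the leading asymptotics only through the two
numbers \(T\) and \(\lambda_*\). For example, at \(a=1/2\) every solution
starting in \(\mathcal X\) collapses on the scale \((T-t)^{1/3}\) with the
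shape \eqref{eq:explicit-intro}. The data with \(\omega_0/\sin x<0\) on \(\T\)
form a \(C^1\)-open set of smooth odd functions, so this blowup is also stable
under odd perturbations.

We do not prove convergence for \(a_0\le a<1/2\) or for \(1/2<a<1\).
Remark~\ref{rem:range} explains what is missing there. Odd symmetry is used
throughout.

\subsection{Related work}

The cases \(a=0\) and \(a=1\) of \eqref{eq:gclm} are due to Constantin, Lax,
and Majda \cite{CLM} and to De Gregorio \cite{DG}. The full family was proposed
in \cite{OSW}. At \(a=0\), large solutions can be analyzed through an explicit
solution formula.

For \(a>0\), the known convergence theorems start near a profile. Elgindi and
Jeong \cite{EJ} constructed smooth profiles for sufficiently small \(a\), and
local stability in that regime was proved in \cite{EGM,CHH}. Chen proved local
stability near \(a=1/2\) on the line \cite{Chen20} and near \(a=1\) on the
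circle \cite{Chen21}. The case \(a=1\) on the line was treated with computer
assistance in \cite{CHH}. For general parameters, Huang and Li \cite{HL} on the
line, and Hou, Qin, and Song \cite{HQS2} on the circle, obtain convergence for
nearby data after adjusting finitely many coefficients. Their arguments allow
unstable directions.

For large data, \cite[Theorem 1.1]{HQS2} proves finite-time blowup for all
\(0<a<1\) when \(\omega_0\) is odd, negative on \((0,\pi)\), and
\(|\omega_0|^{-a}\) is integrable. That theorem gives neither a rate nor a
profile. The finiteness of \(T\) in Theorem~\ref{thm:rate} is essentially their
result. To our knowledge the remaining assertions of
Theorems~\ref{thm:rate} and~\ref{thm:main} are new.

Several tools below come from earlier work. The sign of the commutator in
Lemma~\ref{lem:lagrange} is due to Bauer, Kolev, and Preston \cite{BKP}; see
also \cite{Preston}. Continuation criteria involving only \(u_x(0,t)\) appear
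in \cite{Chen25,HQS2}. The conserved density \(|\omega|^{-a}\) is the basis of
the blowup criterion in \cite{HQS2}, and Section~\ref{sec:rate-proof} localizes
that argument. Normalizations that subtract \(u_x(0,t)\), and weighted
cancellations for the Hilbert transform, are standard in the local stability
theory \cite{EGM,CHH,Chen20,HL}. Signed weighted forms like those of
Lemma~\ref{lem:forms} go back to \cite{CCF} and were used for the De Gregorio
equation in \cite{Chen25}. The functional in Lemma~\ref{lem:fisher} is modeled
on the invariant \(\int\omega_x^2/\omega\) of Lei, Liu, and Ren \cite{LLR}.

\subsection{Strategy of the proof}

We choose the rescaling so that the vorticity slope and the transport rate at
the origin both equal one. A Riccati inequality then bounds the rescaled strain
at the origin by two. For \(a\le1/2\), the rescaled flow therefore points away
from the origin at all times, whatever the data.

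Theorem~\ref{thm:rate} requires that no vorticity concentrate below the chosen
length scale. We obtain this from a closed differential inequality for a
truncated moment. A local derivative estimate upgrades it to pointwise bounds
near the origin, and a monotone quantity carries those bounds along
characteristics.

For Theorem~\ref{thm:main}, let \(W\) be the negative of the rescaled vorticity
and \(\bar W\) the corresponding profile. We use a truncated version of
\[
 \int_0^\infty\bar W\,\Phi\Bigl(\frac W{\bar W}\Bigr)\frac{\dd x}{x^3},
 \qquad \Phi(F)=F-1+\frac{F^{-a}-1}{a}\ge0 .
\]
The part linear in \(W\) evolves by an exactly quadratic expression. For the
weight \(x^{-3}\), its quadratic term is minus the square of an
\(\dot H^{1/2}\) norm. The part involving \(W^{-a}\) obeys a continuity
equation, in which no Hilbert transform appears. The first-order terms of the
two parts cancel. The remaining interaction can be maximized pointwise over all
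\(F>0\), so no smallness is needed. A Schur test built from the profile then
absorbs it into the \(\dot H^{1/2}\) norm. At \(a=1/2\) we also multiply the
entropy by a function of the spatial rate, which adds damping when the outgoing
flow is weak.

\subsection{Conventions and organization}

We write \(H=H_\R\) for the transform with kernel \(1/(\pi(x-y))\), and
\(\Lambda=H\partial_x\). Bars denote stationary quantities. Constants \(c,C>0\)
may depend on \(a\) and \(\omega_0\), but not on time. We use the standard local
theory: smooth odd data give a unique smooth odd solution, and \(\omega\) is
unbounded on \(\T\times[0,T)\) if \(T<\infty\) \cite[Section 3]{HQS2}.

Section~\ref{sec:scales} fixes the rescaling. Section~\ref{sec:rate} proves
Theorem~\ref{thm:rate}. Section~\ref{sec:entropy} derives the entropy
inequality, and Section~\ref{sec:convergence} deduces Theorem~\ref{thm:main}.
Appendix~\ref{app:hilbert} contains the Hilbert-transform computations.

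\section{Characteristics and selection of the scales}\label{sec:scales}

This section records the bounds that hold along characteristics and uses them
to define the rescaled evolution. From now on \(0<a<1\) and
\(\omega_0\in\mathcal X\).

\subsection{The Riccati inequality}

Put \(w=-\omega\) and \(h=u_x\). The sign \(w\ge0\) on \([0,\pi]\) is preserved
by the flow. By oddness,
\begin{equation}\label{eq:biot}
 u(x)=\frac1\pi\int_0^\pi w(y)
 \log\left|\frac{\tan\frac x2+\tan\frac y2}{\tan\frac x2-\tan\frac y2}\right|\dd y,
 \qquad
 h(x)=\frac1\pi\operatorname{p.v.}\!\int_0^\pi\frac{w(y)\sin y}{\cos x-\cos y}\dd y .
\end{equation}
Hence \(u\ge0\) on \([0,\pi]\) and \(h(0,t)>0>h(\pi,t)\). If
\(w=\sum_{j\ge1}w_j\sin jx\), define
\[
 \mathcal N(x,t)=\sum_{j,k\ge1}\frac{\min(j,k)}{\max(j,k)}\,w_jw_k\cos((j-k)x).
\]

\begin{lemma}\label{lem:lagrange}
We have \(\mathcal N\ge0\), and along the characteristics \(\dot X=au(X,t)\),
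\begin{equation}\label{eq:riccati}
 \dot w=hw,\qquad \dot h=\tfrac12(h^2-w^2-a\mathcal N).
\end{equation}
On \((0,\pi]\), set \(Z=(h_+^2+w^2)/w\) where \(w>0\), and \(Z=0\) where
\(w=0\). Then:
\begin{enumerate}[label=\emph{(\roman*)}]
\item \(w\le Z\), \(h\le Z\), and \(Z\) is nonincreasing along characteristics.
For every \(r>0\), \(Z(\cdot,0)\) is bounded on \([r,\pi]\).
\item If \(T<\infty\), then \(h(0,t)\ge2/(T-t)\) for all \(t<T\).
\end{enumerate}
\end{lemma}

\begin{proof}
The sign of \(\mathcal N\) and \eqref{eq:riccati} are verified in
Appendix~\ref{app:hilbert}. Where \(w>0\),
\[
 \dot Z=\frac{2h_+\dot h-h_+^2h}{w}+hw\le-h_+w+hw\le0 .
\]
At an initial zero of \(w\) in \((0,\pi]\) we have \(h<0\), and
\eqref{eq:riccati} preserves \(w=0\) and \(h\le0\). Near such a zero
\(Z(\cdot,0)=w(\cdot,0)\). This proves (i).

Suppose that \(h(0,t_1)<M<2/(T-t_1)\). For small \(r\), the characteristics
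starting in \([0,r]\) have \(h\le M\) at time \(t_1\). Afterwards they satisfy
\(h\le M/(1-M(t-t_1)/2)\), so \(w\) is bounded on them. By (i), \(w\) is also
bounded on all other characteristics. This contradicts \(T<\infty\).
\end{proof}

\subsection{Normalization of the rescaled equation}

Define
\[
 \Theta(t)=\frac1{h(0,0)}+\int_0^t\exp\Bigl(\int_0^sh(0,s')\dd s'\Bigr)\dd s,
 \qquad C_\omega=\frac{\Theta'}{\Theta},\qquad
 C_l=\frac{w_x(0,t)}{C_\omega}.
\]
Let \(\tau=\int_0^tC_\omega\dd s\) and \(L=\pi C_l\), and set
\[
 W(x,\tau)=C_\omega^{-1}w(x/C_l,t),\qquad
 U(x,\tau)=C_lC_\omega^{-1}u(x/C_l,t).
\]
We also write
\[
 b(\tau)=U_x(0,\tau),\qquad N(\tau)=C_\omega^{-2}\mathcal N(0,t),\qquad
 v=U-bx,\qquad G=1+\frac{av}x .
\]
Since \(\partial_tw_x(0,t)=(1-a)h(0,t)w_x(0,t)\), the scaling rates are
\begin{equation}\label{eq:rates}
 \frac{\mathrm d}{\mathrm d\tau}\log C_\omega=b-1,\qquad
 c_l:=\frac{\mathrm d}{\mathrm d\tau}\log L=1-ab .
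\end{equation}
The equation on \((0,L)\) becomes
\begin{equation}\label{eq:W}
 W_\tau+xGW_x=(1+v_x)W,\qquad W_x(0,\tau)=1,\qquad W(L,\tau)=0 .
\end{equation}
At the origin, \eqref{eq:riccati} reads
\begin{equation}\label{eq:b}
 b'=\tfrac12\bigl(b(2-b)-aN\bigr),\qquad b(0)=1 .
\end{equation}
Together with \(N\ge0\) and \(U\ge0\), this gives
\begin{equation}\label{eq:outgoing}
 0<b<2,\qquad G=c_l+\frac{aU}x\ge c_l>1-2a .
\end{equation}
The rescaled solution exists for all \(\tau\ge0\). Indeed, if \(T=\infty\) then
\(\Theta\to\infty\). If \(T<\infty\), then \(b<2\) and
Lemma~\ref{lem:lagrange}(ii) give
\begin{equation}\label{eq:Clower}
 C_\omega\ge(T-t)^{-1}.
\end{equation}

\subsection{The whole-line velocity and the periodic correction}

Unless stated otherwise, \(W\) is extended by zero outside \([-L,L]\). For odd
\(\eta\), define
\[
 K\eta(x)=\frac1\pi\int_0^\infty\eta(y)\log\Bigl|\frac{x+y}{x-y}\Bigr|\dd y,
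 \qquad
 \calV\eta(x)=K\eta(x)-\frac{2x}\pi\int_0^\infty\frac{\eta(y)}y\dd y .
\]
Then \(K=\Lambda^{-1}\) on odd functions, and
\begin{equation}\label{eq:Vx}
 (\calV\eta)_x=-xH(\eta/x)
 =\frac2\pi\operatorname{p.v.}\!\int_0^\infty\frac{\eta(y)}y\,\frac{x^2}{y^2-x^2}\dd y .
\end{equation}
The logarithm in \(K\) is at least \(2\min(x,y)/\max(x,y)\). If \(\eta\ge0\) on
\((0,\infty)\), it follows that
\begin{equation}\label{eq:Vlower}
 -\frac{\calV\eta(x)}x\le\frac2\pi\int_0^x\frac{\eta(y)}y\Bigl(1-\frac{y^2}{x^2}\Bigr)\dd y .
\end{equation}
The next lemma is proved in Appendix~\ref{app:hilbert}.

\begin{lemma}\label{lem:forms}
Let \(\eta\) be odd and measurable, with \(|\eta|\le C\min(|x|^3,|x|^{-1})\).
Then \(\xi=x^{-2}\calV\eta\) belongs to \(H^1(\R)\), and
\[
 \int_0^\infty\frac{\eta\,(\calV\eta)_x}{x^3}\dd x=0,\qquad
 \int_0^\infty\frac{\eta\,\calV\eta}{x^4}\dd x\ge\int_0^\infty\xi\Lambda\xi\dd x\ge0 .
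\]
\end{lemma}

The difference between the periodic and whole-line velocities has a favorable
sign.

\begin{lemma}\label{lem:periodic}
Write \(v=\calV W+e\) on \((-L,L)\), and put
\(\varepsilon=L^{-4}\int_0^LxW\dd x\). Then
\[
 |\partial_x^ke|\le C\varepsilon|x|^{3-k}\qquad(|x|\le L/2,\ k=0,1,2).
\]
If \(\phi>0\) and \(-x\phi'\le3\phi\), then
\((1+a)e_x\phi+ae\phi'\le0\) on \((0,L)\).
\end{lemma}

\begin{proof}
Let
\[
 S(x)=\log\frac{\sin(\pi x/2L)}{\pi x/2L}
 =-\sum_{n\ge1}\frac{\zeta(2n)}n\Bigl(\frac x{2L}\Bigr)^{2n},\qquad |x|<2L .
\]
By \eqref{eq:biot},
\[
 e(x)=\frac1\pi\int_0^LW(y)\bigl[S(y+x)-S(y-x)-2xS'(y)\bigr]\dd y .
\]
For \(|x|\le L/2\) and \(|y|\le L\), the bracket is a fixed smooth function of
\((x/L,y/L)\). It is odd in \(y\) and vanishes to third order at \(x=0\). This
proves the bounds.

All derivatives of \(S\) are nonpositive on \([0,2L)\). Hence
\(e=-\sum_{j\ge1}e_jx^{2j+1}\) on \([0,L)\), with \(e_j\ge0\). The last
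assertion follows from \((1+a)(2j+1)>3a\).
\end{proof}

\section{The blowup rate}\label{sec:rate}

We first exclude concentration below the unit rescaled length. We then obtain
pointwise bounds near the origin and convert them into Theorem~\ref{thm:rate}.

\subsection{A truncated moment}

For \(y>0\), let
\[
 \phi_y(x)=\min\Bigl\{\frac1x,\frac{y^2}{x^3}\Bigr\},\qquad
 D(y,\tau)=\frac2\pi\int_0^LW\phi_y\dd x .
\]

\begin{proposition}\label{prop:moment}
For all \(y>0\) and \(\tau\ge0\),
\begin{equation}\label{eq:moment}
 \frac y{D(y,\tau)}\ge\frac{y\mathrm e^{-\tau}}{D(y\mathrm e^{-\tau},0)}
 -\frac{9a^2}{12a+2}\,y .
\end{equation}
Consequently there is \(L_*>0\) such that, for all \(\tau\),
\begin{equation}\label{eq:moment-bounds}
 L\ge L_*,\qquad \varepsilon\le C,\qquad D(y,\tau)\le Cy\quad(0<y\le L_*).
\end{equation}
\end{proposition}

\begin{proof}
Test \eqref{eq:W} against \(\phi_y\) and use
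\((x\phi_y)_x=-y\partial_y\phi_y\). This gives
\[
 D_\tau+yD_y-D=\frac2\pi\int_0^LW\bigl[(1+a)v_x\phi_y+av\phi_y'\bigr]\dd x .
\]
By Lemma~\ref{lem:periodic}, replacing \(v\) by \(\calV W\) can only increase
the right side. Split \(W=W_1+W_2\), where \(W_1=W\mathbf 1_{|x|<y}\), and
split \(D=D_1+D_2\) in the same way.

The function \(x^3\phi_y\) is nondecreasing and equals \(x^2\) on \((0,y)\).
Symmetrizing \eqref{eq:Vx} therefore gives
\[
 \frac2\pi\int_0^LW(\calV W)_x\phi_y\dd x
 =-\frac2{\pi^2}\int_0^L\!\!\int_0^L\frac{W(x)W(z)}{xz}\,
 \frac{x^3\phi_y(x)-z^3\phi_y(z)}{x^2-z^2}\dd x\dd z\le-\frac{D_1^2}2 .
\]
Next, \eqref{eq:Vlower} yields
\[
 \frac2\pi\int_0^LW_1\,\calV W\,\phi_y'\dd x\le\frac{D_1^2}2,\qquad
 \frac2\pi\int_0^LW_2\,\calV W_1\,\phi_y'\dd x\le3D_1D_2 .
\]
Finally, \(\int_0^LW_2\,\calV W_2\,\phi_y'\dd x\le0\) by
Lemma~\ref{lem:forms}, because \(\phi_y'=-3y^2x^{-4}\) for \(x>y\). Altogether,
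\[
 D_\tau+yD_y-D\le3aD_1D_2-\frac{D_1^2}2\le\frac{9a^2}{12a+2}D^2 .
\]
Integration of \(y/D\) along \(y=y_0\mathrm e^\tau\) proves \eqref{eq:moment}.

Choose \(M\) with \(D(y,0)\le My\) for all \(y\). Since \(9a^2<12a+2\), we get
\(D(y,\tau)\le2My\) for \(y\le1/(2M)\). If \(L\le1/(2M)\), then
\[
 b=\frac1L\int_0^LW\cot\frac{\pi x}{2L}\dd x\le D(L,\tau)\le1,
\]
so \(L\) is increasing by \eqref{eq:rates}. Hence
\(L\ge L_*:=\min\{L(0),1/(2M)\}\). The bound on \(\varepsilon\) follows from
\(L^{-4}x\le L_*^{-2}\phi_{L_*}(x)\) on \((0,L)\).
\end{proof}

\subsection{Regularity near the origin}

Put \(f=W/x\). This function is even, Lipschitz on \(\R\), and smooth on
\((-L,L)\). It satisfies
\begin{equation}\label{eq:f}
 f_\tau+xGf_x=qf,\qquad q=v_x-\frac{av}x=v_x+1-G,\qquad f(0,\tau)=1 .
\end{equation}

\begin{lemma}\label{lem:fisher}
Let \(\chi_0\ge0\) be smooth, even, and supported in \([-r,r]\). Let \(r'>r\),
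\(0<\delta\le1\), and \(\chi(x)=\chi_0(x/\delta)\). Suppose that, at a given
time,
\[
 r'\delta\le L/2,\qquad 0<f\le M\ \text{on }[0,r'\delta],\qquad
 D(\delta,\tau)\le M\delta .
\]
Then \(I=\int_\R\chi f_x^2/f\dd x\) satisfies
\begin{equation}\label{eq:fisher}
 I'\le\int_\R\frac{f_x^2}f\Bigl[\bigl((1-a)v_x-G\bigr)\chi+Gx\chi'\Bigr]\dd x
 +C(1+\sqrt I),
\end{equation}
where \(C\) may depend on \(\chi_0,r',M\) but not on \(\delta\).
\end{lemma}

\begin{proof}
The function \(z=f_x/f\) solves \(z_\tau+xGz_x=-(1+av_x)z+q_x\).
Differentiating \(I=\int\chi fz^2\) gives the integral in \eqref{eq:fisher},
plus \(2\int\chi f_xq_x\). By \eqref{eq:Vx},
\[
 q_x=-xHf_x+q_1,\qquad
 q_1=-(1-a)Hf-a\int_0^1s\,Hf(sx)\dd s+\Bigl(e_x-\frac{ae}x\Bigr)_x .
\]
Let \(k(x,y)=(x\chi(x)-y\chi(y))/(x-y)\). This kernel is smooth, and
\[
 |k_{xy}|\le C\delta^{-2}\min(1,\delta^2/x^2)\min(1,\delta^2/y^2).
\]
Symmetrization and two integrations by parts give
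\[
 \Bigl|2\int_\R x\chi f_xHf_x\dd x\Bigr|
 =\frac1\pi\Bigl|\iint k_{xy}f(x)f(y)\dd x\dd y\Bigr|
 \le C\delta^{-2}D(\delta,\tau)^2\le C .
\]
To estimate \(q_1\), split \(f\) at \(|y|=r'\delta\). The inner part is bounded
in \(L^2\). By evenness, the Hilbert transform of the outer part is at most
\(CD(\delta,\tau)/\delta\) in absolute value on \(|x|\le r\delta\).
Minkowski's inequality and Lemma~\ref{lem:periodic} now give
\(\|q_1\|_{L^2(-r\delta,r\delta)}\le C\). Since \(\int\chi f_x^2\le MI\), the
lemma follows.
\end{proof}

\begin{proposition}\label{prop:core}
For every sufficiently small \(\delta>0\),
\[
 |f-1|\le C\sqrt\delta,\qquad |v_x|\le C\delta
 \qquad\text{on }[0,\delta]\times[0,\infty),
\]
with \(C\) independent of \(\delta\).
\end{proposition}

\begin{proof}
By \eqref{eq:Vlower}, \eqref{eq:moment-bounds}, and Lemma~\ref{lem:periodic},
\(G\ge1-Cx\) for \(x\le L_*/2\). Take \(\delta\le\min(1,L_*/4)\) so small that
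\(G\ge1/2\) on \([0,2\delta]\) for all \(\tau\). Require also that
\begin{equation}\label{eq:boot}
 |f-1|\le\tfrac12,\qquad |v_x|\le\tfrac14
\end{equation}
hold strictly on \([0,2\delta]\) at \(\tau=0\). Backward characteristics remain
in \([0,2\delta]\), so \(f>0\) there at all times. Assume \eqref{eq:boot} on
\([0,\delta]\times[0,\tau_1]\). We improve it.

First consider a characteristic lying in \([\delta,1.03\delta]\) at a time
\(\tau\le\tau_1\). At most \(0.06\) time units earlier, it was at \(x=\delta\)
or at its initial position. There \(f\le2\) and \(U_x=b+v_x\le3\). By
\eqref{eq:riccati} and \eqref{eq:rates}, the derivative of \(U_x\) along it is
at most \(U_x+U_x^2/2\le12\) while \(0\le U_x\le4\). Thus \(U_x\le4\) during
this interval, and \(q\le9/2\) in \eqref{eq:f}. It follows that
\[
 f\le3,\qquad v_x\le4\qquad\text{on }[0,1.03\delta].
\]

Fix a smooth even \(\chi_0\) that is positive exactly on \((-1.02,1.02)\), is
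nonincreasing on \([0,\infty)\), and satisfies \(-x\chi_0'\ge10\chi_0\) for
\(x\ge1\). The bracket in \eqref{eq:fisher} is then at most \(-\chi/4\).
Lemma~\ref{lem:fisher} gives \(I'\le-I/4+C(1+\sqrt I)\). Hence \(I\le C\),
independently of \(\delta\) and \(\tau_1\). In particular,
\[
 |f(x)-f(y)|\le C|x-y|^{1/2}\qquad(|x|,|y|\le1.01\delta).
\]
This bounds \(f-1\). For \(x\in[0,\delta]\), it also bounds the contribution of
\(|y-x|<\delta/100\) to \(Hf(x)\). The rest of that integral is at most
\(CD(\delta,\tau)/\delta\le C\). Therefore \(|v_x|=|-xHf+e_x|\le C\delta\). For
small \(\delta\) these bounds improve \eqref{eq:boot}, and continuity in
\(\tau\) completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rate}}\label{sec:rate-proof}

Fix \(\delta\le L_*/4\) such that \eqref{eq:boot} holds on \([0,\delta]\) for
all \(\tau\).

\medskip\noindent\textit{Step 1: The lifespan.}
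Fix \(t_0<T\), and put \(r=\delta/C_l(t_0)\le\pi/4\). Then
\(w(rs,t_0)\ge\delta C_\omega(t_0)s/2\) for \(0\le s\le1\). Since \(u\ge0\), the
function \(w\) remains positive on \((0,r]\). With \(\beta=(1-a)/2\) and
\(\psi(s)=s^{-\beta}(1-s)\), set
\[
 Y(t)=\int_0^1\psi(s)\,w(rs,t)^{-a}\dd s .
\]
This integral is finite, and \(Y(t_0)^{1/a}\le C/C_\omega(t_0)\).

For \(x,y\le r\), the logarithm in \eqref{eq:biot} is at least \(xy/r^2\).
Jensen's inequality on \([1/4,1/2]\) then gives
\[
 \frac{u(x,t)}x\ge\frac1\pi\int_0^1s\,w(rs,t)\dd s\ge cY^{-1/a}
 \qquad(0<x\le r).
\]
We have \((w^{-a})_t+a(uw^{-a})_x=0\) and \(-s\psi'\ge\beta\psi\). Integration
by parts, which produces no boundary terms, yields \(Y'\le-cY^{1-1/a}\). Thus
\((Y^{1/a})'\le-c\), and \(T-t_0\le C/C_\omega(t_0)\). In particular
\(T<\infty\). With \eqref{eq:Clower},
\begin{equation}\label{eq:Comega}
 (T-t)^{-1}\le C_\omega\le C(T-t)^{-1}.
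\end{equation}

\medskip\noindent\textit{Step 2: The spatial bounds.}
Consider the characteristic through \((x,\tau)\), where \(\delta<x\le L\). Let
\(\tau'\) be the last earlier time at which it was at \(\delta\), or put
\(\tau'=0\) if there is no such time. At time \(\tau'\) we have
\(Z\le CC_\omega(\tau')\), by \eqref{eq:boot} in the first case and by
Lemma~\ref{lem:lagrange}(i) in the second. The monotonicity of \(Z\) and
\eqref{eq:Comega} give
\begin{equation}\label{eq:exit}
 \max\{W(x,\tau),U_x(x,\tau)\}\le C\frac{C_\omega(\tau')}{C_\omega(\tau)}
 \le C\mathrm e^{-c(\tau-\tau')} .
\end{equation}
In particular \(G\le C\), so \(x\le C\mathrm e^{C(\tau-\tau')}\). For some
\(\sigma\in(0,1)\), we conclude that
\begin{equation}\label{eq:envelope}
 W\le C\min(x,x^{-\sigma}),\qquad v_x\le C\qquad\text{on }(0,L].
\end{equation}
Also \(W\ge x/2\) on \([0,\delta]\), and \(\lambda(t)\) is comparable to
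\(1/C_l\). This proves (i) and (ii).

\medskip\noindent\textit{Step 3: A lower bound for \(N\).}
Let \(W^{\rm per}=\sum_{j\ge1}\widehat W_j\sin k_jx\), with \(k_j=\pi j/L\), be
the periodic extension of \(W\). Define
\begin{equation}\label{eq:P}
 P(y)=\sum_{j\ge1}\widehat W_j(1-\mathrm e^{-k_jy})
 =\frac2\pi\int_0^L\frac{W(x)}x\,\frac{y^2}{x^2+y^2}\dd x+O(y^2L^{-2}).
\end{equation}
The second expression is exact if \(W^{\rm per}\) is integrated over
\((0,\infty)\), and the error bound follows from \eqref{eq:envelope}.
Appendix~\ref{app:hilbert} shows that
\begin{equation}\label{eq:PN}
 |P(ry)-P(y)|^2\le N\Delta(r),\qquad
 \Delta(r)=\frac12\log\frac{(1+r)^2}{4r}+\frac14\Bigl(\frac{r-1}{r+1}\Bigr)^2 .
\end{equation}
By Step 2, \(y/8\le P(y)\le C_1y\) for all small \(y\), uniformly in \(\tau\).
Taking \(r=16C_1\) and one small \(y\) in \eqref{eq:PN} gives \(N\ge c\). Then
\eqref{eq:b} implies \(\sup_\tau b<2\). Hence there is \(c_*>0\) such that
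\begin{equation}\label{eq:cstar}
 G\ge c_l\ge c_*\qquad\text{if }a\le1/2 .
\end{equation}

\medskip\noindent\textit{Step 4: Focusing for \(a\le1/2\).}
By \eqref{eq:cstar} and \eqref{eq:Clower},
\(\lambda\le C\mathrm e^{-c_*\tau}\le C(T-t)^{c_*}\). The periodic velocity
kernel is bounded by the whole-line kernel, so
\(U/x\le KW/x\le Cx^{-\sigma}\).

After time \(\tau'\), the characteristic of Step 2 moves outward at least
exponentially fast. The logarithm of its physical position has
\(\tau\)-derivative \(aU/x\), whose integral is therefore bounded. So its
physical position \(X\) satisfies
\begin{equation}\label{eq:physical}
 X\le C/C_l(\tau'),\qquad w(X,t)\le CC_\omega(\tau').
\end{equation}
For \(x\le\delta\), the same bounds hold with \(\tau'=\tau\). A positive lower
bound for \(X\) bounds \(\tau'\), and hence bounds \(w\). This proves (iii),
after decreasing \(\sigma\). \qed

\medskip
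We will also need compactness away from the origin.

\begin{lemma}\label{lem:compact}
If \(a\le1/2\), then
\(\limsup_{\tau\to\infty}\|f(\cdot,\tau)\|_{H^1(-R,R)}<\infty\) for every \(R\).
\end{lemma}

\begin{proof}
By \eqref{eq:cstar}, \(W>0\) on \((0,\delta\mathrm e^{c_*\tau}]\) and
\(L\to\infty\). Proposition~\ref{prop:core} gives \(\delta'>0\) with
\(v_x\le c_*/2\) on \([0,\delta']\). Choose a smooth even cutoff \(\chi\) that
is positive on \([-R,R]\), is nonincreasing on \([0,\infty)\), and satisfies
\(-x\chi'\ge M\chi\) for \(x\ge\delta'\). For large \(M\), \eqref{eq:envelope}
and \eqref{eq:cstar} bound the bracket in \eqref{eq:fisher} by \(-c_*\chi/2\).
Lemma~\ref{lem:fisher}, used at scale one for large \(\tau\), then bounds
\(I\). Since \(f\le C\), the assertion follows.
\end{proof}

\section{The relative entropy}\label{sec:entropy}

In this section \(0<a\le1/2\). We compare an arbitrary solution of \eqref{eq:W}
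with the profile, and reduce the decay of the entropy to one pointwise
inequality.

\subsection{The coefficients determined by the profile}

We use the following facts from \cite[Theorems 1.2 and 1.3, Corollary 3.10,
Proposition 5.2]{HQS1}; the whole-line construction is that of \cite{HQWW}.
After a change of amplitude and length, they give a smooth odd \(\bar W\),
positive on \((0,\infty)\), with \(\bar W'(0)=1\) and \(\bar W\le C/x\). Put
\[
 \bar U=K\bar W,\quad \bar b=\bar U'(0),\quad \bar v=\calV\bar W,\quad
 \bar G=1+\frac{a\bar v}x,\quad \bar c_l=1-a\bar b .
\]
Then
\begin{equation}\label{eq:profile}
 x\bar G\bar W'=(1+\bar v')\bar W,\qquad 1<\bar b<2,
\end{equation}
and \(\bar G\) is nonincreasing on \([0,\infty)\) and convex as a function of
\(x^2\). In the notation of \cite{HQS1}, \(\bar G\) is a dilate of \(g\), and
\(\bar b=2/(1+a\mu)\) with \(0<\mu<1\). For the explicit profile at \(a=1/2\),
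these properties can be read off from \eqref{eq:explicit}. Up to a dilation of
\(\Omega_a\),
\begin{equation}\label{eq:dictionary}
 \Omega_a=-\frac{\bar W}{\bar b-1},\qquad \gamma_a=\frac{\bar c_l}{\bar b-1}.
\end{equation}

Let \(m=-\bar v/x=\bar b-\bar U/x\) and \(p=xm'\). The function \(m\) vanishes
at zero, is nondecreasing, and is concave in \(x^2\). Therefore
\begin{equation}\label{eq:mp}
 0\le p\le2m<4,\qquad 1\ge\bar G=1-am\ge\bar c_l>1-2a .
\end{equation}
Define
\begin{equation}\label{eq:coefficients}
\begin{aligned}
 A&=3-(1+a)\frac{x\bar W'}{\bar W}=2-a+(1+a)\frac{(1-a)m+p}{\bar G},\\
 d&=\bar GA-(1-a)=1+(1-2a)m+(1+a)p,\\
 \Psi&=\frac{3\bar U}x+(1+a)p,\qquad
 B=\frac{\bar c_l}{2+2a}-\frac{ap}6 .
\end{aligned}
\end{equation}
The second expressions for \(A\) and \(d\) follow from \eqref{eq:profile} and
\(\bar v'=-m-p\). All four functions are bounded, and \(A\ge2-a+p\),
\(d\ge1\), \(\Psi>0\). Since \(a\bar U/x=\bar G-\bar c_l\), we also have
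\begin{equation}\label{eq:algebra}
 d-\frac a3A\Psi=(2+2a)AB-(1-a).
\end{equation}

\subsection{A Hardy inequality and a scalar inequality}

\begin{lemma}\label{lem:hardy}
Every odd \(\xi\in H^1(\R)\) satisfies
\[
 \int_0^\infty\frac{\bar WA}{x\Psi}\,\xi^2\dd x\le\int_0^\infty\xi\Lambda\xi\dd x .
\]
\end{lemma}

\begin{proof}
Let \(\rho=\bar WA=3\bar W-(1+a)x\bar W'\), which is positive on
\((0,\infty)\). Differentiating \(K[\bar W(r\,\cdot)](x)=\bar U(rx)/r\) at
\(r=1\) gives \(K(x\bar W')=x\bar U'-\bar U=-xp\). Hence \(K\rho=x\Psi\).

Let \(\varphi\) be odd, bounded, and compactly supported away from zero. The
kernel of \(K\) is symmetric and positive. Cauchy--Schwarz and the Schur test
give
\[
 \Bigl(\int_0^\infty\varphi\xi\Bigr)^2
 \le\int_0^\infty\xi\Lambda\xi\int_0^\infty\varphi K\varphi
 \le\int_0^\infty\xi\Lambda\xi\int_0^\infty\frac{K\rho}\rho\,\varphi^2 .
\]
Take \(\varphi=(\rho/K\rho)\,\xi\,\mathbf 1_{1/n<|x|<n}\) and let
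\(n\to\infty\).
\end{proof}

\begin{lemma}\label{lem:scalar}
For \(d_1>0\), \(d_2\ge0\), and \(F>0\),
\[
 -d_1(F-1)-\frac{d_2}a(F^{-a}-1)\le\frac{(d_2-d_1)^2}{d_1+(1+2a)\min(d_1,d_2)} .
\]
\end{lemma}

\begin{proof}
By homogeneity we may take \(d_1=1\) and \(d_2=\theta\). The supremum of the
left side over \(F\) is
\[
 Q(\theta)=1+\frac{\theta-(1+a)\theta^{1/(1+a)}}a .
\]
For \(\theta\ge1\), use \(Q(1)=Q'(1)=0\) and \(Q''\le1/(1+a)\). At
\(\theta=0\) there is equality. For \(0<\theta<1\), the desired inequality
rearranges to
\[
 \theta^{a/(1+a)}\le\frac{1+(1+2a)\theta}{1+2a+\theta}.
\]
With \(\theta=\mathrm e^{-2z}\) and \(\beta=a/(1+a)\), this says
\(\tanh(\beta z)\ge\beta\tanh z\). That holds by concavity.
\end{proof}

\subsection{The entropy inequality}

Let \(F=W/\bar W\) and \(\Phi(F)=F-1+(F^{-a}-1)/a\). Since
\(\Phi(F)\ge F-1-\log F\),
\begin{equation}\label{eq:Phi}
 \Phi(F)\ge\tfrac12(1-F)_+^2,\qquad
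 |F-1|\le C\bigl(\Phi(F)+\sqrt{\Phi(F)}\bigr).
\end{equation}
Call a positive \(C^1\) function \(R(\tau)\) an \emph{admissible radius} on a
time interval if, on that interval,
\[
 R\le L/2,\qquad 0\le R'\le c_*R,\qquad W>0\ \text{on }(0,R].
\]
By \eqref{eq:cstar}, \(R=\delta\mathrm e^{c_*\tau}\) is admissible. Every
constant radius is admissible for large \(\tau\). Define
\[
 \calH(\tau)=\int_0^R\bar W\,\Phi(F)\frac{\dd x}{x^3}+\int_R^LW\frac{\dd x}{x^3}\ge0 ,
\]
and
\begin{equation}\label{eq:Gamma}
 \Gamma(x,\tau)=A\min\Bigl\{G,\ \frac{1+2a}{2+2a}\min(G,\bar G)+B\Bigr\}.
\end{equation}

\begin{proposition}[Entropy inequality]\label{prop:entropy}
Let \(R\) be admissible and \(\mu>0\). Suppose that, at a time \(\tau\), a
number \(\ell>-1\) satisfies
\begin{equation}\label{eq:criterion}
 \Gamma(x,\tau)+\ell\ge1-a+\mu\qquad(0<x\le R).
\end{equation}
Then, at that time,
\begin{equation}\label{eq:entropy}
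 \calH'\le\ell\calH+E(R)+C_\mu L^{-2},
\end{equation}
where
\[
 E(R)=\frac{\bar W(R)\bar G(R)}{aR^2}
 +\int_R^\infty\Bigl(d+\frac{A\Psi}{12a}\Bigr)\frac{\bar W}{x^3}\dd x\le CR^{-3}.
\]
\end{proposition}

\begin{proof}
Put \(\eta=W-\bar W\) and \(\tilde v=\calV\eta\), so that
\(v=\bar v+\tilde v+e\). The slopes of \(W\) and \(\bar W\) agree at zero. Thus
\(\eta\), \(v\), \(\bar v\), and \(\tilde v\) are all \(O(x^3)\) there, and the
integrations by parts below have no boundary terms at the origin. Write
\[
 \calH=\mathcal M+\mathcal J+\int_R^\infty\frac{\bar W}{x^3}\dd x,
\]
where
\[
 \mathcal M=\int_0^\infty\frac\eta{x^3}\dd x,\qquad
 \mathcal J=\frac1a\int_0^R\frac{\bar W^{1+a}}{x^3}\bigl(W^{-a}-\bar W^{-a}\bigr)\dd x .
\]
The last term in \(\calH\) is nonincreasing.

\medskip\noindent\textit{Step 1: The linear moment.}
Let \(\calT v=(1+a)v_x-3av/x\). Subtract \eqref{eq:profile} from \eqref{eq:W}
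and integrate by parts, using \(W(L,\tau)=0\). We obtain
\[
 \mathcal M'=-\mathcal M+\int_0^\infty
 \bigl[\eta\,\calT\bar v+\bar W\,\calT\tilde v+\eta\,\calT\tilde v\bigr]\frac{\dd x}{x^3}
 +\int_0^LW\,\calT e\,\frac{\dd x}{x^3}.
\]
The last integral is nonpositive by Lemma~\ref{lem:periodic}. Also
\(1-\calT\bar v=d\), and another integration by parts gives
\(\int\bar W\,\calT\tilde v\,x^{-3}=\int\bar WA\tilde v\,x^{-4}\).
Lemmas~\ref{lem:forms} and~\ref{lem:hardy} bound the quadratic term. Thus
\begin{equation}\label{eq:M}
 \mathcal M'\le\int_0^\infty\frac{\bar W}{x^3}
 \Bigl[-d(F-1)+A\frac{\tilde v}x-\frac{3aA}\Psi\Bigl(\frac{\tilde v}x\Bigr)^2\Bigr]\dd x .
\end{equation}

\medskip\noindent\textit{Step 2: The inverse moment.}
By \eqref{eq:W},
\[
 (W^{-a})_\tau+(xGW^{-a})_x=(1-a)W^{-a},
\]
and the profile satisfies the stationary version of this identity. The weight
\(\bar W^{1+a}x^{-3}\) has logarithmic derivative \(-A/x\). The boundary
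contribution to \(\mathcal J'\) at \(x=R\) is
\[
 \frac{\bar W}{aR^3}\bigl[(R'-RG)F^{-a}+R\bar G-R'\bigr]\le\frac{\bar W\bar G}{aR^2}.
\]
Set
\[
 d_*=GA-(1-a)=d+aA\,\frac{\tilde v+e}x .
\]
The interior contribution is
\(a^{-1}\int_0^R\bar Wx^{-3}(d-d_*F^{-a})\dd x\). Hence
\begin{equation}\label{eq:J}
 \mathcal J'\le\frac{\bar W(R)\bar G(R)}{aR^2}+\int_0^R\frac{\bar W}{x^3}
 \Bigl[-\frac{d_*}a(F^{-a}-1)-A\frac{\tilde v+e}x\Bigr]\dd x .
\end{equation}

\medskip\noindent\textit{Step 3: Absorption.}
Add \eqref{eq:M} and \eqref{eq:J}, and subtract \(\ell\calH\). On \((0,R)\) the
two terms \(A\tilde v/x\) cancel. The coefficient of \(\bar W/x^3\) there is
\begin{equation}\label{eq:inner}
 -(d+\ell)(F-1)-\frac{d_*+\ell}a(F^{-a}-1)
 -\frac{3aA}\Psi\Bigl(\frac{\tilde v}x\Bigr)^2-A\frac ex .
\end{equation}
We have \(d+\ell>0\), and \eqref{eq:criterion} gives \(d_*+\ell>0\). Apply
Lemma~\ref{lem:scalar} to the first two terms. By \eqref{eq:algebra}, the
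denominator in that lemma is
\[
 \frac a3A\Psi+(2+2a)\Bigl[AB+\frac{1+2a}{2+2a}A\min(G,\bar G)+\ell-(1-a)\Bigr]
 \ge\frac a3A\Psi+2\mu .
\]
By Cauchy--Schwarz, the first two terms of \eqref{eq:inner} are therefore at
most
\[
 \frac{a^2A^2(\tilde v+e)^2}{x^2(\frac a3A\Psi+2\mu)}
 \le\frac{3aA}\Psi\Bigl(\frac{\tilde v}x\Bigr)^2+\frac{a^2A^2}{2\mu}\Bigl(\frac ex\Bigr)^2 .
\]
Only terms containing \(e\) remain. By \eqref{eq:envelope},
\(\varepsilon\le CL^{-2}\), so \(|e|\le CL^{-2}x^3\) on \((0,R)\). These terms
contribute at most
\[
 C_\mu\int_0^{L/2}\bar W\bigl(L^{-2}x^{-1}+L^{-4}x\bigr)\dd x\le C_\mu L^{-2}.
\]
On \((R,\infty)\), the coefficient of \(\bar W/x^3\) is
\[
 d-(d+\ell)F+A\frac{\tilde v}x-\frac{3aA}\Psi\Bigl(\frac{\tilde v}x\Bigr)^2
 \le d+\frac{A\Psi}{12a}.
\]
This proves \eqref{eq:entropy}.
\end{proof}

\section{Convergence to the profile}\label{sec:convergence}

We now verify \eqref{eq:criterion} in the two parameter regimes. In both cases
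the outcome is the following estimate.

\begin{proposition}\label{prop:decay}
Let \(0<a<a_0\) or \(a=1/2\). For an admissible radius
\(R=R_0\mathrm e^{c_*\tau}\), we have \(\calH(\tau)\le C\mathrm e^{-c\tau}\).
\end{proposition}

\subsection{The range \texorpdfstring{\(0<a<a_0\)}{0<a<a0}}

By \eqref{eq:outgoing} and \eqref{eq:mp}, each of \(G\), \(\bar G\), and
\(\bar c_l\) exceeds \(1-2a\). Since \(p<4\) and \(a<1/3\),
\[
 \Gamma\ge(2-a+p)\Bigl(1-2a-\frac{ap}6\Bigr)
 \ge(2-a)(1-2a)+(1-3a)p\ge1-a+2\mu,
\]
where \(2\mu=1-4a+2a^2\). This number is positive because \(a<a_0\).
Proposition~\ref{prop:entropy}, with \(\ell=-\mu\), gives
\[
 \calH'\le-\mu\calH+C\mathrm e^{-2c_*\tau}.
\]
This proves Proposition~\ref{prop:decay} in this range.

\subsection{The explicit profile at \texorpdfstring{\(a=1/2\)}{a=1/2}}

Here the bound \(G>1-2a\) is too weak. We use instead that a small value of
\(G\) forces a large value of \(N\), which makes \(c_l\) increase.

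Multiply \(C_l\) by \(5/16\), so that \(W_x(0,\tau)=16/5\), and dilate the
profile in the same way. The evolution equation, \eqref{eq:moment},
\eqref{eq:P}, \eqref{eq:PN}, and Proposition~\ref{prop:entropy} are unchanged.
We now have
\begin{equation}\label{eq:explicit}
 \bar W=\frac{16}5\frac x{(1+x^2)^2},\qquad \bar U=\frac85\frac x{1+x^2},
 \qquad \bar b=\frac85,\qquad \bar c_l=\frac15 .
\end{equation}
In terms of \(s=x^2/(1+x^2)\),
\[
\begin{gathered}
 \bar G=1-\tfrac45s,\qquad p=\tfrac{16}5s(1-s),\qquad A=\tfrac32(1+4s),\\
 d=1+\tfrac{24}5s(1-s),\qquad \Psi=\tfrac{24}5(1-s^2),\qquad
 B=\tfrac1{15}(1-2s)^2 .
\end{gathered}
\]
Since \(A\bar G\ge3/2\) and \(B\ge0\),
\begin{equation}\label{eq:Gamma-half}
 \Gamma\ge\min\bigl\{\tfrac32(1+4s)G,\ (1+4s)G+AB,\ 1\bigr\}
 \ge\min\{(1+4s)G,\,1\}.
\end{equation}
Equation \eqref{eq:b} becomes \(c_l'=N/8-c_l(1-c_l)\), where \(0<c_l<1\).
Define
\[
 \hat c=c_l+10^{-3},\qquad \Upsilon=\hat c^{-2/5},\qquad
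 \ell_0=-\Upsilon'/\Upsilon .
\]
Then \(\sup\Upsilon\le16\inf\Upsilon\), and
\begin{equation}\label{eq:ell}
 \ell_0\ge\frac N{20\hat c}-\frac25(1-c_l)\ge-0.4 .
\end{equation}
We claim that, for all large \(\tau\),
\begin{equation}\label{eq:claim}
 \Gamma+\ell_0\ge0.519\qquad\text{on }(0,L).
\end{equation}
All estimates in the next three steps are for sufficiently large \(\tau\).

\medskip\noindent\textit{Step 1: The interval \(0<x\le1/4\).}
Since \(D(y,0)/y\to64/(5\pi)\) as \(y\to0\), inequality \eqref{eq:moment} gives
\begin{equation}\label{eq:Dhalf}
 D(y,\tau)\le(1+o(1))\frac{64y}{5\pi-18y},
\end{equation}
uniformly for \(0<y\le1/8\). By \eqref{eq:Vlower} and
\(1-z^2\le\min\{1,1/(4z^2)\}\), we have \(-\calV W/x\le D(x/2,\tau)\). With
Lemma~\ref{lem:periodic}, this gives \(G\ge1-1.2x\) for \(x\le1/4\). On this
interval \(4s\ge3.76x^2\) and \(s\le1/17\). Hence
\[
 (1+4s)G\ge1-1.2x+2.63x^2\ge0.86,\qquad
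 AB=\tfrac1{10}(1-12s^2+16s^3)\ge0.09 .
\]
So \(\Gamma\ge0.95\), and \eqref{eq:claim} holds here by \eqref{eq:ell}.

\medskip\noindent\textit{Step 2: The interval \(1/4\le x\le16\).}
Equations \eqref{eq:Vlower} and \eqref{eq:P}, with \(1-z^2\le1/(1+z^2)\), give
\(P(x)\ge2-2G-o(1)\). Also \(P(y)\le D(y,\tau)+o(1)\) for fixed \(y\), so
\eqref{eq:Dhalf} gives \(P(1/10)\le0.4605\). Write \(\Delta=\Delta(10x)\). By
the arithmetic--geometric mean inequality and \eqref{eq:PN},
\[
 \frac N{20\hat c}+1.8\Delta\hat c\ge0.6\sqrt{N\Delta}\ge0.6\,(1.539-2G).
\]
Insert this in \eqref{eq:ell}, and use \(4s>0.2\) and \(G\ge c_l\). The result
is
\begin{equation}\label{eq:middle}
 (1+4s)G+\ell_0\ge0.5234-0.0018\Delta+(4s+0.2-1.8\Delta)\,c_l .
\end{equation}

We check that the last bracket is positive. For \(r\ge1\),
\[
 0\le\Delta'(r)=\frac{r-1}{2r(r+1)}+\frac{r-1}{(r+1)^3}
 \le\frac{3-2\sqrt2}2+\frac1{27}<\frac18 .
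\]
For \(x\le1\), the bracket is therefore at least
\[
 4s+0.425-2.25x=\frac{0.425-2.25\,x(1-x)^2-0.075x^2}{1+x^2}>0,
\]
because \(x(1-x)^2\le4/27\). For larger \(x\), monotonicity of \(s\) and
\(\Delta\) gives the following bounds.
\[
\begin{array}{c|c|c|c}
 x&[1,2]&[2,8]&[8,16]\\\hline
 \text{lower bound for }4s+0.2&2.2&3.4&4.1\\
 \text{upper bound for }\Delta(10x)&1.06&1.75&2.10
\end{array}
\]
The right side of \eqref{eq:middle} is thus at least \(0.519\). By
\eqref{eq:Gamma-half} and \eqref{eq:ell}, the claim holds on \((0,16]\).

\medskip\noindent\textit{Step 3: The interval \(x\ge16\).}
Apply Proposition~\ref{prop:entropy} with the constant radius \(16\),
\(\ell=\ell_0-0.01\), and \(\mu=0.009\). The corresponding entropy
\(\calH_{16}\) satisfies
\begin{equation}\label{eq:weighted}
 (\Upsilon\calH_{16})'\le-0.01\,\Upsilon\calH_{16}+\Upsilon\bigl(E(16)+CL^{-2}\bigr).
\end{equation}
For \(x\ge16\) we have \(\bar W\le3.2x^{-3}\), \(\bar G\le0.204\), and
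\(d+A\Psi/6\le1.07\). Hence \(E(16)\le2\cdot16^{-5}\), and
\[
 \limsup_{\tau\to\infty}\calH_{16}\le1600E(16)<0.0032 .
\]
For the profile, the integral in \eqref{eq:P} over \((0,\infty)\) equals
\(\frac85(1-(1+y)^{-2})\). Moreover, \(\int_0^\infty x\bar W\dd x=4\pi/5\).
Cauchy--Schwarz and \eqref{eq:Phi} give
\[
 P(2)\ge\frac{64}{45}-\frac2\pi\Bigl(\frac{4\pi}5\Bigr)^{1/2}(2\calH_{16})^{1/2}
 -\frac2\pi\int_{16}^\infty\frac{\bar W}x\dd x-o(1)\ge1.34 .
\]
By \eqref{eq:Dhalf}, \(P(1/20)\le0.22\). Since \(\Delta(40)<1.41\), inequality
\eqref{eq:PN} yields \(N\ge0.88\). For \(x\ge16\) we have \(1+4s\ge4.98\), and
so
\[
 (1+4s)G+\ell_0\ge5.38\,\hat c+\frac{0.88}{20\hat c}-0.406\ge0.56 .
\]
This proves \eqref{eq:claim}.

\medskip
We may now use the radius \(R_0\mathrm e^{c_*\tau}\) with the same \(\ell\) and
\(\mu\). The forcing term in the analogue of \eqref{eq:weighted} is then
\(O(\mathrm e^{-2c_*\tau})\). Since \(\Upsilon\) is bounded above and below,
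the proof of Proposition~\ref{prop:decay} is complete. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

For \(1\le r\le R(\tau)\), the bounds \eqref{eq:Phi} and \eqref{eq:envelope}
give
\[
 \int_0^\infty|W-\bar W|\frac{\dd x}x\le Cr^2\bigl(\calH+\sqrt\calH\bigr)+Cr^{-\sigma}.
\]
Take \(r=\mathrm e^{c'\tau}\) with \(c'>0\) small. By
Proposition~\ref{prop:decay}, the left side decays exponentially.
Lemma~\ref{lem:compact} upgrades this to locally uniform convergence. The tail
bound in \eqref{eq:envelope} then gives
\begin{equation}\label{eq:uniform}
 \|W(\cdot,\tau)-\bar W\|_{L^\infty(\R)}\longrightarrow0 .
\end{equation}
Furthermore,
\[
 \Bigl|b-\frac2\pi\int_0^L\frac Wx\dd x\Bigr|\le CL^{-2}\int_0^LxW\dd x\le CL^{-\sigma},
\]
so \(|b-\bar b|\le C\mathrm e^{-c\tau}\). By \eqref{eq:rates}, both
\(C_\omega\mathrm e^{-(\bar b-1)\tau}\) and \(C_l\mathrm e^{-\bar c_l\tau}\)
have finite positive limits. Since
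\(T-t=\int_\tau^\infty C_\omega^{-1}\dd\tau'\), there is \(\lambda_*>0\) with
\[
 (T-t)C_\omega\longrightarrow\frac1{\bar b-1},\qquad
 \lambda_*(T-t)^{\gamma_a}C_l\longrightarrow1 .
\]
Now \(\omega(x,t)=-C_\omega W(C_lx,\tau)\) for \(|x|\le\pi\), and dilations act
continuously on \(C_0(\R)\). Hence \eqref{eq:uniform} and
\eqref{eq:dictionary} prove \eqref{eq:main}. Finally,
\(C_\omega\le CC_l^{1/\gamma_a}\), so \eqref{eq:physical} gives
\(|\omega(x,t)|\le C|x|^{-1/\gamma_a}\). \qed

\begin{remark}[The remaining parameters]\label{rem:range}
Proposition~\ref{prop:entropy} and the last argument apply to every
\(0<a\le1/2\). For \(a_0\le a<1/2\), the only missing step is the verification
of \eqref{eq:criterion} with a suitable \(\ell\). The method used at \(a=1/2\)
needs quantitative pointwise bounds on the profile, which we have not
established in that interval. For \(a>1/2\) there is a further obstacle, since
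\eqref{eq:outgoing} no longer guarantees an outgoing flow.
\end{remark}

\appendix
\section{Identities for the Hilbert transform}\label{app:hilbert}

This appendix supplies the three computations quoted in
Sections~\ref{sec:scales} and~\ref{sec:rate}.

\begin{proof}[Proof of \eqref{eq:riccati}]
The equation for \(w\) is \eqref{eq:gclm}. Apply \(H_\T\) to \eqref{eq:gclm},
and use the identity \(2H_\T(\omega h)=h^2-\omega^2\) for mean-zero \(\omega\).
This gives
\[
 h_t+auh_x=\tfrac12(h^2-w^2)+a\bigl(uh_x-H_\T(u\omega_x)\bigr).
\]
Write \(h=\sum_{j\ne0}h_j\mathrm e^{ijx}\), where \(h_{\pm j}=w_j/2\) for
\(j\ge1\). In the last bracket, the coefficient of
\(h_jh_k\mathrm e^{i(j+k)x}\) is
\[
 \frac kj\bigl(1-\operatorname{sgn}k\,\operatorname{sgn}(j+k)\bigr).
\]
It equals \(-2|k/j|\) if \(jk<0\) and \(|j|>|k|\), equals \(-1\) if \(j=-k\),
and vanishes otherwise. The bracket is therefore \(-\mathcal N/2\). Finally,
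\[
 \mathcal N=\sum_{n\ge1}(2n-1)\Bigl|\sum_{j\ge n}\frac{w_j}j\,\mathrm e^{ijx}\Bigr|^2\ge0 .
 \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:forms}]
If \(g,xg\in L^2(\R)\), then \(H(xg)=xHg-\pi^{-1}\int g\). By skew-adjointness
of \(H\),
\begin{equation}\label{eq:commutator}
 \int_\R xg\,Hg\dd x=\frac1{2\pi}\Bigl(\int_\R g\dd x\Bigr)^2 .
\end{equation}
Take the odd function \(g=\eta/x^2\). By \eqref{eq:Vx},
\((\calV\eta)_x=-xH(xg)=-x^2Hg\). Thus \eqref{eq:commutator} proves the first
identity of the lemma.

Integrating from zero gives
\[
 \xi(x)=-\int_0^1s\,[H(xg)](sx)\dd s,\qquad
 \frac{\xi(x)}x=-\int_0^1s^2\,Hg(sx)\dd s .
\]
Both functions lie in \(L^2\) by Minkowski's inequality. Since
\(\xi'+2\xi/x=-Hg\), we obtain \(\xi\in H^1\) and \(g=\Lambda\xi+2H(\xi/x)\).
Apply \eqref{eq:commutator} to \(\xi/x\) to find
\[
 \int_\R g\xi\dd x=\int_\R\xi\Lambda\xi\dd x
 +\frac1\pi\Bigl(\int_\R\frac\xi x\dd x\Bigr)^2 .
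\]
The integrands are even, so the second assertion follows.
\end{proof}

\begin{proof}[Proof of \eqref{eq:PN}]
Give \(H^1(\R)\) the norm
\(\|\varphi\|^2=\frac12\int(\varphi^2+\varphi'^2)\dd z\). Its reproducing kernel
is \(\mathrm e^{-|z-z'|}\). At the points \(z_j=\log k_j\), this kernel takes
the values \(\min(j,k)/\max(j,k)\). Cauchy--Schwarz therefore gives
\[
 \Bigl|\sum_{j\ge1}\widehat W_j\varphi(z_j)\Bigr|^2\le N\|\varphi\|^2 .
\]
Choose \(\varphi(z)=\exp(-y\mathrm e^z)-\exp(-ry\mathrm e^z)\). The sum is then
\(P(ry)-P(y)\), and
\[
 \|\varphi\|^2=\frac12\int_0^\infty(\mathrm e^{-k}-\mathrm e^{-rk})^2\frac{\dd k}k
 +\frac12\int_0^\infty k(\mathrm e^{-k}-r\mathrm e^{-rk})^2\dd k=\Delta(r).
 \qedhere
\]
\end{proof}

\end{document}
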